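\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Amenability of Convergence Group Actions]{Amenability of Convergence Group Actions via Orbit Uniform Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The boundary action of a group acting properly on a Gromov hyperbolic space is known to be amenable under a growth bound, and also when the action is geometrically finite with amenable parabolic subgroups. We show that neither the growth bound nor geometric finiteness is needed: a convergence action on a compact metrizable space is topologically amenable if and only if its parabolic subgroups are amenable. Every convergence action is amenable with respect to every non-atomic quasi-invariant measure. As a consequence, a convergence group is exact if its parabolic subgroups are exact, and bi-exact if they are amenable. The proof combines C.~Yang's orbit uniform metric with an entropy estimate for nonsingular isometric actions.
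\end{abstract}

\maketitle

\section{Introduction}
Let a countable group $G$ act by homeomorphisms on a compact metrizable space $M$. For a map $m$ from $M$ to the space $\Prob(G)\subset\ell^1(G)$ of probability measures, put
$$
\Delta_gm(\xi)=\|m(g\xi)-g\,m(\xi)\|_1 .
$$
The action is \textit{topologically amenable} if there are continuous maps $m_n$ such that $\Delta_gm_n\to0$ uniformly for each $g\in G$. It is \textit{amenable with respect to} a quasi-invariant probability measure $\mu$ if there are Borel maps $m_n$ such that $\Delta_gm_n\to0$ in $L^1(\mu)$ for each $g\in G$. The latter condition is equivalent to Zimmer's original definition \cite{Zim78}; see \cite{AR00}.

Boundaries of negatively curved spaces are a basic source of amenable actions. Adams \cite{Ada94} proved that a hyperbolic group acts amenably on its Gromov boundary. Adams \cite{Ada96} and Kaimanovich \cite{Kai04} extended this to groups of isometries of proper hyperbolic spaces under growth hypotheses, such as bounded geometry of the space or finiteness of the critical exponent. Some hypothesis is necessary, because point stabilizers of a topologically amenable action are amenable, while every countable group occurs as a parabolic subgroup. Ozawa \cite{Oza06} treated relatively hyperbolic groups, that is, geometrically finite actions. There the parabolic subgroups turn out to be the only obstruction, and the group is exact as soon as they are. The related work on hyperfiniteness of boundary actions also assumes additional structure, such as hyperbolicity of the group \cite{MS20}, relative hyperbolicity \cite{Kar22}, or an invariant tree decomposition \cite{KM26}.

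These results leave open the general problem of boundary amenability: \textit{in the absence of both a growth bound and geometric finiteness, are non-amenable parabolic subgroups still the only obstruction?} Its natural setting is the class of convergence actions. This class contains the boundary actions of all groups acting properly on proper hyperbolic spaces \cite{Tuk94, Bow99} and the actions on Floyd boundaries \cite{Kar03}. Ding and Zalloum \cite{DZ26} recently realized every convergence action on a perfect metrizable compactum by a proper action on a hyperbolic space, but such a realization need not satisfy any growth bound.

We answer the question affirmatively. In all statements about convergence actions, $G$ is countably infinite and $M$ has at least three points. A \textit{parabolic subgroup} is the stabilizer of a parabolic point, which need not be bounded.

\begin{theorem}\label{topological}
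A convergence action of $G$ on a compact metrizable space $M$ is topologically amenable if and only if every parabolic subgroup is amenable.
\end{theorem}

\begin{theorem}\label{measured}
Let $G$ act on a compact metrizable space $M$ as a convergence group, and let $\mu$ be a quasi-invariant Borel probability measure. The action is amenable with respect to $\mu$ if and only if every atom of $\mu$ has amenable stabilizer. In either case, the orbit equivalence relation is hyperfinite on a $\mu$-conull set.
\end{theorem}

The classical proofs average along rays towards a boundary point. A version of this method works at conical points. A ray towards a non-conical point, however, leaves every neighborhood of an orbit, and there is no control on the geometry that it meets. Geometric finiteness avoids this difficulty by allowing only countably many non-conical limit points. By Yang--Yang \cite{YY26} and Yang \cite{Yan26}, every non-elementary geometrically infinite action has uncountably many.

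Our tool at these points is the \textit{orbit uniform metric} of Yang \cite{Yan26},
$$
d_u(\xi,\eta)=\sup_{g\in G}d(g\xi,g\eta),
$$
where $d$ is a compatible metric on $M$. Yang proved that this invariant metric is complete, and that its isolated points in the limit set are the conical and the bounded parabolic points. We add the following two properties.

\begin{proposition}\label{polish}
Let $Y\subset M$ be the set of non-conical points of a convergence action.
\begin{itemize}
\item[(1)] The space $(Y,d_u)$ is complete and separable, and it has the same Borel sets as $(Y,d)$.
\item[(2)] There is a $G$-equivariant Borel map $\kappa$ from the set of pairs of distinct points of $Y$ to $\Prob(G)$.
\end{itemize}
\end{proposition}

It therefore suffices to attach to a point of $Y$ a random second point of $Y$, in an almost equivariant way. The main step of the paper shows that an invariant separable metric always makes this possible.

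\begin{theorem}\label{isometric}
Let a countable group $G$ act by isometries on a complete separable metric space $Y$, and let $\mu$ be a quasi-invariant Borel probability measure. For every finite $S\subset G$ and $\eps>0$, there is a Borel function $\phi\colon Y\times Y\to[0,\infty)$ such that each $\lambda_x=\phi(x,\cdot)\mu$ is a probability measure and
$$
\int_Y\|\lambda_{sx}-s_*\lambda_x\|\,d\mu(x)<\eps\qquad\text{for all }s\in S,
$$
where $\|\cdot\|$ is the total variation norm.
\end{theorem}

The conclusion is a nonsingular relative of the weak compactness of Ozawa and Popa \cite{OP10}. An obvious candidate for $\lambda_x$ is the normalized restriction of $\mu$ to a small ball about $x$, but the Lebesgue density theorem is not available in a general metric space. We show instead that the increments of a reversible random walk reveal only a sublinear amount of information about its starting point, and we obtain $\lambda_x$ from the resulting spectral estimate.

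The same method has consequences for the acting group. For relatively hyperbolic groups, they go back to \cite{Oza06}.

\begin{theorem}\label{exact}
Let $G$ act on a compact metrizable space as a convergence group.
\begin{itemize}
\item[(1)] $G$ is exact if and only if every parabolic subgroup is exact.
\item[(2)] If every parabolic subgroup is amenable, then $G$ is bi-exact.
\end{itemize}
\end{theorem}

In particular, a convergence group with exact parabolic subgroups satisfies the Novikov conjecture \cite{Hig00}, and a convergence group with amenable parabolic subgroups has a solid von Neumann algebra \cite{Oza04, BO08}.

\subsection*{Structure of the paper}
Section~\ref{sec:convergence} fixes the terminology and puts the convergence property in a uniform form. Section~\ref{sec:orbit} contains the proof of Proposition~\ref{polish}. In Section~\ref{sec:isometric}, which is independent of the others, we prove Theorem~\ref{isometric}. Section~\ref{sec:conical} deals with conical points. We deduce Theorems~\ref{topological} and~\ref{measured} in Section~\ref{sec:amenability}, and Theorem~\ref{exact} in Section~\ref{sec:further}.

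\section{Convergence Group Actions}\label{sec:convergence}
In this section, we review the definitions that we need and describe conical points by a numerical invariant. General references are \cite{Tuk94, Bow99}. We fix a compatible metric $d$ on $M$ and three distinct points $a_1,a_2,a_3\in M$. The notation $g\to\infty$ means that $g$ leaves every finite subset of $G$.

\begin{definition}
A sequence $\{g_n\}$ of distinct elements of $G$ is a \textit{convergence sequence} with \textit{repelling point} $a$ and \textit{attracting point} $b$ if $g_n\to b$ uniformly on compact subsets of $M\setminus\{a\}$. The action is a \textit{convergence action} if every sequence of distinct elements has such a subsequence.
\end{definition}

Inverting the elements of a convergence sequence gives a convergence sequence with the roles of $a$ and $b$ exchanged.

\begin{definition}
A point $\xi$ is \textit{conical} if it is the repelling point of a convergence sequence $\{g_n\}$ for which $g_n\xi$ tends to a point other than the attracting point. It is \textit{parabolic} if its stabilizer $G_\xi$ is infinite and every convergence sequence in $G_\xi$ has attracting point $\xi$.
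\end{definition}

A conical point $\xi$ is not isolated in $M$, since at least two of the three sequences $\{g_n^{-1}a_i\}$ tend to $\xi$.

It is convenient to give each group element an approximate attracting point. For $g\in G$, choose $i\ne j$ minimizing $d(ga_i,ga_j)$, and set $\alpha(g)=ga_i$.

\begin{lemma}\label{alpha}
If $\{g_n\}$ is a convergence sequence with attracting point $b$, then $\alpha(g_n)\to b$. Moreover, the following hold.
\begin{itemize}
\item[(1)] For every $\delta>0$ there is a finite symmetric set $F_\delta\subset G$ such that, for all $g\notin F_\delta$ and $z\in M$,
$$
d(z,\alpha(g^{-1}))<\delta\quad\text{or}\quad d(gz,\alpha(g))<\delta .
$$
\item[(2)] For fixed $h,k\in G$, we have $d(\alpha(hgk),h\alpha(g))\to0$ as $g\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Two of the three sequences $\{g_na_i\}$ tend to $b$. Hence the minimal distance used to define $\alpha(g_n)$ tends to $0$. The minimizing pair involves at least one of these two sequences, so $\alpha(g_n)\to b$.

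If (1) fails, it fails for some points $z_n$ and a convergence sequence $\{g_n\}$, with repelling point $a$ and attracting point $b$. As $\alpha(g_n^{-1})\to a$, the points $z_n$ eventually avoid a neighborhood of $a$. Thus $g_nz_n$ and $\alpha(g_n)$ both tend to $b$, a contradiction. It is likewise enough to check (2) along a convergence sequence $\{g_n\}$, and then $\{hg_nk\}$ is a convergence sequence with attracting point $hb$.
\end{proof}

For $g\in G$ and $\xi\in M$, define
$$
v(g,\xi)=d(g\xi,\alpha(g)),\qquad c(\xi)=\limsup_{g\to\infty}v(g,\xi).
$$

\begin{lemma}\label{cfunction}
The function $c$ is Borel and $G$-invariant, and $\xi$ is conical if and only if $c(\xi)>0$. A non-conical point with infinite stabilizer is parabolic.
\end{lemma}

\begin{proof}
Each $v(g,\cdot)$ is continuous, so $c$ is Borel. Invariance follows from Lemma~\ref{alpha}(2), because $|v(g,h\xi)-v(gh,\xi)|\le d(\alpha(g),\alpha(gh))$.

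By Lemma~\ref{alpha} and compactness, $c(\xi)>0$ if and only if there is a convergence sequence $\{g_n\}$ for which $g_n\xi$ tends to a point other than the attracting point. The repelling point of such a sequence must be $\xi$, so this says that $\xi$ is conical. Finally, if $c(\xi)=0$, then $\alpha(g)\to\xi$ as $g\to\infty$ in $G_\xi$, which gives the last assertion.
\end{proof}

\section{The Orbit Uniform Metric on Non-Conical Points}\label{sec:orbit}
In this section, we study the invariant Borel set $Y=\{\xi\in M: c(\xi)=0\}$. It consists of the non-conical limit points together with the domain of discontinuity. The group $G$ acts on $(Y,d_u)$ by isometries. Both parts of Proposition~\ref{polish} rest on the fact that the maps $g\mapsto g\xi$, for $\xi\in Y$, are all asymptotic to the single map $\alpha$.

\begin{proof}[Proof of Proposition~\ref{polish}]
(1) The space $(M,d_u)$ is complete by \cite[Theorem~1.5]{Yan26}. Since $|c(\xi)-c(\eta)|\le d_u(\xi,\eta)$, the subset $Y$ is $d_u$-closed, and so it is complete.

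Fix $\eps>0$. For a nonempty finite set $E\subset G$, let
$$
Y_E=\{\xi\in Y: v(g,\xi)\le\eps\text{ for all }g\notin E\}.
$$
These countably many sets cover $Y$. For $\xi,\eta\in Y_E$, we have
$$
d_u(\xi,\eta)\le\max\Big\{2\eps,\ \max_{g\in E}d(g\xi,g\eta)\Big\}.
$$
As $M$ is compact and $E$ is finite, $Y_E$ is covered by finitely many sets of $d_u$-diameter at most $2\eps$. This proves separability. Closed $d_u$-balls are $d$-closed, and by separability every $d_u$-open subset of $Y$ is a countable union of such balls. Together with $d\le d_u$, this shows that the Borel structures agree.

(2) Let $\xi\ne\eta$ lie in $Y$. Then $d(g\xi,g\eta)\le v(g,\xi)+v(g,\eta)\to0$ as $g\to\infty$. Consequently, the set
$$
Z(\xi,\eta)=\{g\in G: d(g^{-1}\xi,g^{-1}\eta)=d_u(\xi,\eta)\}
$$
is finite and nonempty. The condition $g\in Z(\xi,\eta)$ is Borel, and $Z(h\xi,h\eta)=hZ(\xi,\eta)$. Let $\kappa(\xi,\eta)$ be the uniform measure on $Z(\xi,\eta)$.
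\end{proof}

We write $\Pi$ for the set of points of $Y$ with non-amenable stabilizer. By Lemma~\ref{cfunction}, these points are parabolic.

\begin{corollary}\label{countable}
The set $\Pi$ is countable.
\end{corollary}

\begin{proof}
A subgroup fixing two distinct points $\xi,\eta\in Y$ preserves $Z(\xi,\eta)$ under left multiplication, so it is finite. The stabilizer of a point of $\Pi$ contains an infinite finitely generated subgroup, as locally finite groups are amenable. This subgroup determines the point, and $G$ has only countably many finitely generated subgroups.
\end{proof}

\section{Nonsingular Isometric Actions}\label{sec:isometric}
In this section, we prove Theorem~\ref{isometric}. Accordingly, $(Y,d_Y)$ now denotes any complete separable metric space with an isometric $G$-action and a quasi-invariant probability measure $\mu$. We may assume that $S$ is symmetric and contains the identity $e$.

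Let $\rho\colon G\times Y\to(0,\infty)$ be the Radon--Nikodym cocycle, normalized by
\begin{equation}\label{change}
\int f(gx)\rho(g,x)\,d\mu(x)=\int f\,d\mu .
\end{equation}
After setting $\rho=1$ on an invariant null set, we have $\rho(gh,x)=\rho(g,hx)\rho(h,x)$ everywhere. The Koopman representation on the real Hilbert space $L^2(\mu)$ is given by $(\pi(g)f)(y)=\rho(g^{-1},y)^{1/2}f(g^{-1}y)$. It satisfies $(\pi(g)f)^2\mu=g_*(f^2\mu)$. Put
$$
\Xi(g)=\langle\pi(g)^{-1}1,1\rangle=\int\rho(g,y)^{1/2}\,d\mu(y).
$$

\subsection{A reversible random walk}
Define
$$
p(x,s)=\frac1{|S|}\cdot\frac{\rho(s,x)}{1+\rho(s,x)}\quad(s\in S\setminus\{e\}),\qquad p(x,e)=1-\sum_{s\ne e}p(x,s).
$$
Then $p(x,\cdot)$ is a strictly positive probability vector on $S$. Since $\rho(s^{-1},sx)=\rho(s,x)^{-1}$, we have
\begin{equation}\label{balance}
p(x,s)=\rho(s,x)\,p(sx,s^{-1}).
\end{equation}

For a word $w=(s_1,\dots,s_n)\in S^n$, write $g_0=e$, $g_k=s_k\cdots s_1$ and $g_w=g_n$. Set
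$$
P_x(w)=\prod_{k=1}^np(g_{k-1}x,s_k),\qquad P(w)=\int P_x(w)\,d\mu(x).
$$
Let $\mathbb E$ be the expectation for the probability measure $P_x(w)\,d\mu(x)$ on $Y\times S^n$. By \eqref{change} and \eqref{balance}, we have $\int\sum_sp(x,s)f(sx)\,d\mu(x)=\int f\,d\mu$. Thus the walk is stationary: each $x_k=g_kx$ has distribution $\mu$.

For strictly positive probability vectors $a,b$ on a finite set, let $\KL(a\|b)=\sum_i a_i\log(a_i/b_i)\ge0$. The mutual information between the starting point and the first $n$ increments is
$$
I_n=\int\KL(P_x\|P)\,d\mu(x).
$$

The next lemma is the only place where the metric is used. It is in the spirit of the fact that piecewise isometries have zero entropy \cite{Buz01}.

\begin{lemma}\label{information}
$I_n/n\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. We first find a Lipschitz map $x\mapsto q(x,\cdot)\in\Prob(S)$ such that $\inf q>0$ and
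\begin{equation}\label{approx}
\int\KL\big(p(x,\cdot)\,\|\,q(x,\cdot)\big)\,d\mu(x)<\eps .
\end{equation}
Choose $\theta\in(0,1)$ with $-\log(1-\theta)<\eps$. Then \eqref{approx} holds with $p'=(1-\theta)p+\theta/|S|$ in place of $q$. Bounded Lipschitz functions are dense in $L^1(\mu)$, so each $p'(\cdot,s)$ is an almost everywhere limit of Lipschitz functions with values in $[\theta/|S|,1]$. Dividing these functions by their sum over $s$ gives Lipschitz probability vectors bounded below by $\theta/|S|^2$. By dominated convergence, one of them satisfies \eqref{approx}.

Put $Q_x(w)=\prod_{k=1}^nq(g_{k-1}x,s_k)$. By stationarity,
\begin{equation}\label{chain}
\int\KL(P_x\|Q_x)\,d\mu(x)=\sum_{k=1}^n\mathbb E\log\frac{p(x_{k-1},s_k)}{q(x_{k-1},s_k)}<n\eps .
\end{equation}
There is $r>0$ such that $q(x,s)\le e^\eps q(y,s)$ for all $s$ whenever $d_Y(x,y)<r$. Because $G$ acts by isometries, it follows that
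\begin{equation}\label{shadow}
d_Y(x,y)<r\ \Longrightarrow\ Q_x(w)\le e^{n\eps}Q_y(w)\quad\text{for all }n\text{ and }w\in S^n.
\end{equation}

By separability, there are points $y_1,\dots,y_L$ whose open $r$-balls cover a Borel set $A$ with $\mu(A)>1-\eps$. Let $U$ be the uniform distribution on $S^n$, and let $Q=(U+Q_{y_1}+\dots+Q_{y_L})/(L+1)$. For every $x\in Y$,
$$
\KL(P_x\|Q)\le\log(L+1)+n\log|S|.
$$
For $x\in A$, the implication \eqref{shadow} gives
$$
\KL(P_x\|Q)\le\log(L+1)+n\eps+\KL(P_x\|Q_x).
$$
Finally, $\int\KL(P_x\|Q)\,d\mu=I_n+\KL(P\|Q)\ge I_n$. Using \eqref{chain}, we obtain
$$
I_n\le\log(L+1)+n\eps\,(2+\log|S|).
$$
The number $L$ does not depend on $n$, and $\eps$ was arbitrary.
\end{proof}

We now turn this into a lower bound for $\Xi$ along the walk. For walks with independent increments, similar uses of Jensen's inequality are classical; see for example \cite{Nev03}.

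\begin{lemma}\label{coefficient}
$\mathbb E\log\Xi(g_w)\ge-I_n$.
\end{lemma}

\begin{proof}
Let $f_w(x)=P_x(w)/P(w)$, a bounded positive probability density, and let $J(w)=\int f_w\log f_w\,d\mu$. Then $I_n=\sum_wP(w)J(w)$.

Let $\bar w=(s_n^{-1},\dots,s_1^{-1})$. Multiplying \eqref{balance} along $w$ gives $P_x(w)=\rho(g_w,x)P_{g_wx}(\bar w)$. Hence $P(w)=P(\bar w)$ by \eqref{change}, and
$$
f_w(x)=\rho(g_w,x)f_{\bar w}(g_wx).
$$
It follows that
$$
\Xi(g_w)=\int\big(f_w(x)f_{\bar w}(g_wx)\big)^{-1/2}f_w(x)\,d\mu(x),
$$
and, by \eqref{change} again, that $\int f_w(x)\log f_{\bar w}(g_wx)\,d\mu(x)=J(\bar w)$. Jensen's inequality for the measure $f_w\mu$ now yields
$$
\log\Xi(g_w)\ge-\tfrac12J(w)-\tfrac12J(\bar w).
$$
Multiply by $P(w)$ and sum over $w$.
\end{proof}

\subsection{A spectral estimate}
Let $\mathcal H=L^2(Y\times Y,\mu\otimes\mu)$, with real scalars. For $\zeta\in\mathcal H$, write $\zeta_x=\zeta(x,\cdot)\in L^2(\mu)$ and define
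$$
(T\zeta)_x=\sum_{s\in S}p(x,s)\,\pi(s)^{-1}\zeta_{sx}.
$$
The operator $T$ preserves nonnegative functions. It is a contraction by convexity of the squared norm and stationarity, and it is self-adjoint by \eqref{change} and \eqref{balance}. Its Dirichlet form is
\begin{equation}\label{energy}
\mathcal E(\zeta)=\langle(1-T)\zeta,\zeta\rangle=\frac12\sum_{s\in S}\int p(x,s)\,\|\zeta_{sx}-\pi(s)\zeta_x\|_2^2\,d\mu(x).
\end{equation}

\begin{lemma}\label{potential}
Let $V\in L^\infty(\mu)$, and suppose that
$$
\int V(x)\|\zeta_x\|_2^2\,d\mu(x)\le\mathcal E(\zeta)
$$
for every nonnegative $\zeta\in\mathcal H$. Then $\int V\,d\mu\le0$.
\end{lemma}

\begin{proof}
Since $\mathcal E\ge0$, we may multiply $V$ by a small positive constant and assume that $|V|\le1/2$. Regard $V$ and $W=(1-V)^{-1/2}$ as functions of the first variable on $Y\times Y$, and also as multiplication operators. Put $B=WTW$. For $\zeta\ge0$, the hypothesis applied to $W\zeta$ gives
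$$
\langle B\zeta,\zeta\rangle\le\langle(1-V)W\zeta,W\zeta\rangle=\|\zeta\|^2 .
$$
The operator $B$ is self-adjoint, and $|\langle B\zeta,\zeta\rangle|\le\langle B|\zeta|,|\zeta|\rangle$ for all $\zeta$. Therefore $\|B\|\le1$. Expanding the $n$-th power, we find
$$
2\ge\|W\|_{\mathcal H}^2\ge\langle B^nW,W\rangle=\mathbb E\Big[\Xi(g_w)\prod_{k=0}^nW(x_k)^2\Big].
$$
Note that $\log W^2=-\log(1-V)\ge V$. By Jensen's inequality, stationarity and Lemma~\ref{coefficient},
$$
\log2\ge(n+1)\int V\,d\mu-I_n .
$$
Divide by $n$ and apply Lemma~\ref{information}.
\end{proof}

\subsection{Proof of Theorem~\ref{isometric}}
Let $\mathcal C\subset L^1(\mu)\times\mathbb R$ be the set of pairs $(h,t)$ such that $h(x)=\|\zeta_x\|_2^2$ and $t\ge\mathcal E(\zeta)$ for some nonnegative $\zeta\in\mathcal H$. This is a convex cone. Indeed, $\pi(s)$ commutes with the operation $(f,f')\mapsto(f^2+f'^2)^{1/2}$, so \eqref{energy} and the triangle inequality in $\mathbb R^2$ give
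$$
\mathcal E\big((\zeta^2+\zeta'^2)^{1/2}\big)\le\mathcal E(\zeta)+\mathcal E(\zeta').
$$

We claim that $(1,0)$ lies in the closure of $\mathcal C$. Otherwise, the Hahn--Banach theorem provides $V\in L^\infty(\mu)$ and $a\in\mathbb R$ such that $\int V\,d\mu>0$ and $\int Vh\,d\mu\le at$ for all $(h,t)\in\mathcal C$. As $(0,1)\in\mathcal C$, we have $a\ge0$. Then $V/(1+a)$ contradicts Lemma~\ref{potential}.

Thus there are nonnegative Borel functions $\zeta^j\in\mathcal H$ such that $\mathcal E(\zeta^j)\to0$ and $h_j(x)=\|\zeta^j_x\|_2^2$ tends to $1$ in $L^1(\mu)$. Put $\psi^j_x=\zeta^j_x/\sqrt{h_j(x)}$ if $0<h_j(x)<\infty$, and $\psi^j_x=1$ otherwise. Then
$$
\|\psi^j-\zeta^j\|^2=\int(\sqrt{h_j}-1)^2\,d\mu\le\|h_j-1\|_1\to0,
$$
so $\mathcal E(\psi^j)\to0$. Since $p>0$, the functions $x\mapsto\|\psi^j_{sx}-\pi(s)\psi^j_x\|_2$ tend to $0$ in measure for each $s\in S$. They are bounded by $2$, so they tend to $0$ in $L^1(\mu)$. By the Cauchy--Schwarz inequality, the probability measures $\lambda_x=(\psi^j_x)^2\mu$ satisfy
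$$
\|\lambda_{sx}-s_*\lambda_x\|\le2\,\|\psi^j_{sx}-\pi(s)\psi^j_x\|_2 .
$$
Hence $\phi=(\psi^j)^2$ has the required properties for large $j$.\qed

\section{Conical Points}\label{sec:conical}
We return to a convergence action of $G$ on $M$. In this section, we prove the following statement, which involves no measure.

\begin{proposition}\label{conical}
There are Borel maps $m_n\colon M\setminus Y\to\Prob(G)$ such that $\Delta_hm_n(\xi)\to0$ for every $h\in G$ and every conical point $\xi$.
\end{proposition}

We attach to $\xi$ an equivariant family of rays in $G$ and show that only finitely many remain once rays that merge are identified. The order used to build the rays is a variant of Bowditch's nesting of annuli \cite{Bow98}. The reduction to finitely many tail classes is modeled on the case of hyperbolic groups; compare \cite{MS20}.

Fix $\delta>0$ such that $d(a_i,a_j)>4\delta$ for $i\ne j$, and let $F=F_\delta$ be given by Lemma~\ref{alpha}. By Lemma~\ref{cfunction}, the sets $M_\delta=\{\xi: c(\xi)>8\delta\}$ are invariant and Borel, and they increase to $M\setminus Y$ as $\delta\to0$. Maps defined on countably many disjoint invariant Borel sets can be combined, so it is enough to construct the $m_n$ on $M_\delta$.

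\subsection{Nested neighborhoods}
Given $\xi\in M_\delta$, put $N_r(g)=\{z\in M: d(gz,g\xi)<r\}$. Write $g<_\xi g'$, or simply $g<g'$, if
$$
N_{3\delta}(g')\subset N_{2\delta}(g)\quad\text{and}\quad\diam g'\big(M\setminus N_{2\delta}(g)\big)\le2\delta .
$$
For fixed $g,g'$, the set of $\xi\in M$ at which either condition fails is a projection of a $\sigma$-compact set. So the relation is Borel in $\xi$. Moreover, $g<_\xi g'$ is equivalent to $gh^{-1}<_{h\xi}g'h^{-1}$.

\begin{lemma}\label{order}
Let $\xi\in M_\delta$.
\begin{itemize}
\item[(1)] The relation $<$ is a strict partial order on $G$, and every interval $\{f: g<f<g'\}$ is finite.
\item[(2)] If $k\notin F$ and $v(k,g\xi)\ge4\delta$, then $g<kg$, and
$$
d(kgz,kg\xi)>v(k,g\xi)-\delta\quad\text{for all }z\notin N_{2\delta}(g).
$$
\end{itemize}
\end{lemma}

\begin{proof}
(1) Transitivity follows from $N_{2\delta}(g')\subset N_{3\delta}(g')$. The set $g(M\setminus N_{2\delta}(g))$ contains at least two of the points $a_i$, so $g<g$ is impossible.

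Given $g<g'$, choose distinct $z,z'\notin N_{2\delta}(g)$. As $\xi$ is not isolated, we may also choose $\xi'\in N_{3\delta}(g')\setminus\{\xi\}$. If $g<f<g'$, then $\xi,\xi'\in N_{2\delta}(f)$ and $z,z'\notin N_{3\delta}(f)$. So the sets $f\{\xi,\xi'\}$ and $f\{z,z'\}$ are at distance at least $\delta$. A convergence sequence sends at least three of these four points to a common limit. Hence there are only finitely many such $f$.

(2) Lemma~\ref{alpha}(1), applied to $k$ and $g\xi$, gives $d(g\xi,\alpha(k^{-1}))<\delta$. If $z\notin N_{2\delta}(g)$, then $d(gz,\alpha(k^{-1}))>\delta$, and the same lemma gives $d(kgz,\alpha(k))<\delta$. This implies the stated inequality and both conditions defining $g<kg$.
\end{proof}

\subsection{Merging rays}
Fix an enumeration of $G$. For $\xi\in M_\delta$ and $g\in G$, let
$$
R(g)=\{kg: k\notin F,\ v(k,g\xi)\ge6\delta\}.
$$
This set is nonempty because $c(g\xi)>8\delta$. By Lemma~\ref{order}, all its elements are larger than $g$, and it has minimal elements. Let $\tau_\xi(g)$ be the minimal element $kg$ for which $k$ comes first in the enumeration. The map $\tau_\xi\colon G\to G$ depends on $\xi$ in a Borel way, and
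\begin{equation}\label{tau}
g<_\xi\tau_\xi(g),\qquad\tau_{h\xi}(gh^{-1})=\tau_\xi(g)h^{-1}.
\end{equation}
We say that $g$ and $g'$ \textit{merge} at $\xi$ if $\tau_\xi^i(g)=\tau_\xi^j(g')$ for some $i,j\ge0$. This is an equivalence relation on $G$.

\begin{lemma}\label{merge}
For every $\xi\in M_\delta$, there are at most $|F|$ merging classes.
\end{lemma}

\begin{proof}
The set $D=\{f\in G: v(f,\xi)>8\delta\}$ is infinite. Fix $g\in G$ and put $g_i=\tau_\xi^i(g)$. We claim that the sequence $\{g_i\}$ meets $Ff$ for all but finitely many $f\in D$. The lemma follows: given $|F|+1$ elements of $G$, one $f$ works for all of them, and then two of their sequences meet.

Choose $z\notin N_{2\delta}(g)$. By Lemma~\ref{order}(2) and induction,
\begin{equation}\label{apart}
d(g_iz,g_i\xi)>5\delta\qquad\text{for all }i\ge1.
\end{equation}
All but finitely many $f\in D$ satisfy
\begin{equation}\label{deep}
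d(fz,f\xi)>7\delta\qquad\text{and}\qquad f\in R(g_0).
\end{equation}
To see the first condition, let $\delta'=\min\{\delta,d(z,\xi)/2\}$ and $f\in D\setminus F_{\delta'}$. By Lemma~\ref{alpha}(1), $\xi$ is within $\delta'$ of $\alpha(f^{-1})$. Then $z$ is not, and so $d(fz,\alpha(f))<\delta$. The second condition follows from Lemma~\ref{alpha}(2), since $v(fg^{-1},g\xi)=d(f\xi,\alpha(fg^{-1}))$.

Suppose that $f$ satisfies \eqref{deep} and that no $g_i$ lies in $Ff$. We show by induction that $f\in R(g_i)$ for every $i$. Assume that $f\in R(g_{i-1})$, and apply Lemma~\ref{alpha}(1) to $k=g_if^{-1}\notin F$ and the point $fz$.

\textit{Case 1}: $d(g_iz,\alpha(k))<\delta$. By \eqref{apart}, we have $v(k,f\xi)=d(g_i\xi,\alpha(k))>4\delta$. Lemma~\ref{order}(2) gives $f<g_i$, contradicting the minimality of $g_i$ in $R(g_{i-1})$.

\textit{Case 2}: $d(fz,\alpha(k^{-1}))<\delta$. By \eqref{deep}, we have $v(k^{-1},g_i\xi)=d(f\xi,\alpha(k^{-1}))>6\delta$. As $k^{-1}\notin F$, this shows that $f=k^{-1}g_i\in R(g_i)$.

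Thus the infinite chain $g_0<g_1<\cdots$ lies below $f$, which contradicts Lemma~\ref{order}(1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{conical}]
For $\xi\in M_\delta$ and $b\in G$, let $\sigma_n(\xi,b)$ be the uniform measure on the $n$ distinct elements $(\tau_\xi^i(b))^{-1}$, $0\le i<n$. If $b$ and $b'$ merge at $\xi$, then $\|\sigma_n(\xi,b)-\sigma_n(\xi,b')\|_1\to0$. Let $m_n(\xi)$ be the average of the measures $\sigma_n(\xi,b)$, where $b$ runs over the first elements of the finitely many merging classes. This is a Borel map.

By \eqref{tau}, right multiplication by $h^{-1}$ takes the merging classes at $\xi$ bijectively to those at $h\xi$, and $\sigma_n(h\xi,bh^{-1})=h\,\sigma_n(\xi,b)$. So $m_n(h\xi)$ and $h\,m_n(\xi)$ differ only by the choice of a representative in each class. Hence $\Delta_hm_n(\xi)\to0$.
\end{proof}

\section{Amenability of Convergence Actions}\label{sec:amenability}
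In this section, we combine the conical and non-conical constructions. To accommodate non-amenable stabilizers, we use the $G$-set $K=G\sqcup\Pi$, which is countable by Corollary~\ref{countable}. The notation $\Delta_gm$ extends to maps $m\colon M\to\Prob(K)$.

\begin{proposition}\label{relative}
Let $\mu$ be a Borel probability measure on $M$. There are Borel maps $m_n\colon M\to\Prob(K)$ such that $m_n(\xi)\in\Prob(G)$ for $\xi\notin\Pi$, and $\int\Delta_gm_n\,d\mu\to0$ for every $g\in G$.
\end{proposition}

\begin{proof}
A convex combination of all translates of $\mu$, with positive weights, is quasi-invariant and dominates a multiple of $\mu$. So we may assume that $\mu$ is quasi-invariant. We define $m_n$ separately on four invariant Borel sets which partition $M$.

On $M\setminus Y$, we use Proposition~\ref{conical}. On $\Pi$, we let $m_n(\xi)$ be the point mass at $\xi\in K$.

The atoms in $Y\setminus\Pi$ form countably many orbits with amenable stabilizers. On such an orbit $G\xi$, choose asymptotically left invariant measures $\nu_n\in\Prob(G_\xi)$, and put $m_n(t\xi)=t\nu_n$, where $t$ runs over representatives of $G/G_\xi$. On the three sets considered so far, $\Delta_gm_n\to0$ pointwise, and dominated convergence applies.

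Let $Y_0\subset Y$ be the remaining set. If it is null, any constant map to $\Prob(G)$ will do. Otherwise, the normalized restriction of $\mu$ to $Y_0$ is a non-atomic quasi-invariant measure on $Y$. By Proposition~\ref{polish}(1), Theorem~\ref{isometric} applies to this measure on $(Y,d_u)$. The resulting measures $\lambda_\xi$ have no atoms, so Proposition~\ref{polish}(2) allows us to define
$$
m(\xi)=\int_{Y\setminus\{\xi\}}\kappa(\xi,\eta)\,d\lambda_\xi(\eta)\in\Prob(G).
$$
By equivariance, $s\,m(\xi)=\int\kappa(s\xi,\eta)\,d(s_*\lambda_\xi)(\eta)$. Therefore
$$
\Delta_sm(\xi)\le\|\lambda_{s\xi}-s_*\lambda_\xi\|.
$$
Letting $S$ exhaust $G$ and $\eps$ tend to $0$ gives the maps $m_n$ on $Y_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{measured}}
If every atom has amenable stabilizer, then the countable set $\Pi$ is null, and Proposition~\ref{relative} shows that the action is amenable. Conversely, suppose that maps $m_n$ witness amenability and that $\xi$ is an atom. Then the measures $m_n(\xi)\in\Prob(G)$ are asymptotically $G_\xi$-invariant. Since $G_\xi$ acts freely on $G$, it is amenable.

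For arbitrary $\mu$, Proposition~\ref{relative} shows that the action on $M\setminus\Pi$ is amenable, and hence so is its orbit equivalence relation. By Connes--Feldman--Weiss \cite{CFW81}, an amenable nonsingular countable equivalence relation is hyperfinite on a conull set. The relation on the countable set $\Pi$ is hyperfinite as well.\qed

\begin{remark}
The null set depends on $\mu$. We do not claim that the orbit equivalence relation is hyperfinite in the Borel sense.
\end{remark}

\subsection{Proof of Theorem~\ref{topological}}
We pass from measures to uniform estimates by the standard convexity argument; compare \cite{AR00, Oza06}. Let $\mathcal M$ be the convex set of continuous maps $M\to\Prob(K)$ whose values are supported in a common finite subset of $K$.

\begin{proposition}\label{uniform}
For every finite $S\subset G$ and $\eps>0$, there is $m\in\mathcal M$ such that $\Delta_sm(\xi)<\eps$ for all $s\in S$ and $\xi\in M$.
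\end{proposition}

\begin{proof}
Put $\Delta_Sm=\sum_{s\in S}\Delta_sm$. Let $\mu$ be a Borel probability measure on $M$. Every Borel map $M\to\Prob(K)$ can be approximated by elements of $\mathcal M$ in $L^1$ of the measure $\mu+\sum_{s\in S}s_*\mu$. Thus Proposition~\ref{relative} gives
\begin{equation}\label{inf}
\inf_{m\in\mathcal M}\int\Delta_Sm\,d\mu=0 .
\end{equation}

The set $\mathcal U=\{f\in C(M): f\ge\Delta_Sm\text{ for some }m\in\mathcal M\}$ is convex. If the proposition fails, then $\mathcal U$ is disjoint from the open convex set $\mathcal O=\{f\in C(M):\max f<\eps\}$. So there is a nonzero signed measure $\mu$ with $\sup_{\mathcal O}\int f\,d\mu\le\inf_{\mathcal U}\int f\,d\mu$. Being bounded above on $\mathcal O$, it is positive, and we normalize it to have mass one. The supremum then equals $\eps$, contradicting \eqref{inf}.
\end{proof}

If every parabolic subgroup is amenable, then $\Pi=\varnothing$ and $K=G$, so Proposition~\ref{uniform} says that the action is topologically amenable. Conversely, in a topologically amenable action every point stabilizer is amenable, by the argument used above for atoms. This proves Theorem~\ref{topological}.\qed

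\section{Further Properties of Convergence Groups}\label{sec:further}
We finish by applying Proposition~\ref{uniform} to the group itself. We use the following formulations from \cite[Chapters~5 and~15]{BO08}. A countable group $G$ is \textit{exact} if and only if, for every finite $S\subset G$ and $\eps>0$, there is a map $\nu\colon G\to\Prob(G)$, with values supported in a common finite set, such that
$$
\|\nu(sx)-s\nu(x)\|_1<\eps\qquad\text{for all }s\in S,\ x\in G.
$$
It is \textit{bi-exact} if it is exact and there is a map $\nu\colon G\to\Prob(G)$ such that
$$
\lim_{x\to\infty}\|\nu(gxh)-g\nu(x)\|_1=0\qquad\text{for all }g,h\in G.
$$

\begin{proof}[Proof of Theorem~\ref{exact}]
(1) Exactness passes to subgroups. For the converse, we follow Ozawa's composition argument \cite{Oza06}. Given $S$ and $\eps$, take $m$ from Proposition~\ref{uniform}, with values supported in a finite set $K_0\subset K$.

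Consider an orbit $Ga\subset K$. The stabilizer $H$ of $a$ is trivial or parabolic, so it is exact. For $b\in Ga$, choose $t_b\in G$ with $t_ba=b$. Choose a map $\nu^H\colon H\to\Prob(H)$ witnessing exactness for $\eps$ and the finite set
$$
\{t_{sb}^{-1}st_b: s\in S,\ b\in K_0\cap Ga\}\subset H.
$$
Let $r\colon G\to H$ be a left $H$-equivariant map, and put $\nu_b(x)=t_b\,\nu^H(r(t_b^{-1}x))$. Having done this for every orbit, we have
$$
\|\nu_{sb}(sx)-s\nu_b(x)\|_1<\eps\qquad\text{for all }s\in S,\ b\in K_0,\ x\in G.
$$
Fix $\xi_0\in M$ and define $\nu(x)=\sum_{b\in K}m(x\xi_0)(b)\,\nu_b(x)$. These measures are supported in a common finite set. For $s\in S$, both $\nu(sx)$ and $s\nu(x)$ are within $\eps$ of $\sum_{b\in K_0}m(x\xi_0)(b)\,\nu_{sb}(sx)$. Hence $G$ is exact.

(2) The group is exact by (1). Fix a proper length function $|\cdot|$ on $G$. By Theorem~\ref{topological}, there are continuous maps $m_n\colon M\to\Prob(G)$ with $\max\Delta_gm_n<1/n$ whenever $|g|\le n$. Put $\nu_n=m_n\circ\alpha$. By Lemma~\ref{alpha}(2) and the uniform continuity of $m_n$, there is $r_n$ such that
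$$
\|\nu_n(gxh)-g\nu_n(x)\|_1<1/n\qquad\text{whenever }|g|,|h|\le n\text{ and }|x|\ge r_n .
$$
We may assume that $r_{n+1}\ge r_n+n$. Let $\theta_n$ be the tent function with support $[r_n,r_{n+2}]$ and value $1$ at $r_{n+1}$. Define $\nu(x)=\sum_{n\ge1}\theta_n(|x|)\nu_n(x)$ for $|x|\ge r_2$, and arbitrarily for the finitely many other $x$. For fixed $g$ and $h$, the difference $|gxh|-|x|$ is bounded, so
$$
\sum_n\big|\theta_n(|gxh|)-\theta_n(|x|)\big|\to0\qquad\text{as }x\to\infty .
$$
The indices $n$ with $\theta_n(|x|)\ne0$ satisfy $|x|\ge r_n$ and tend to infinity with $x$. Therefore $\|\nu(gxh)-g\nu(x)\|_1\to0$, and $G$ is bi-exact.
\end{proof}

\end{document}
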